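# A SQUARED-LOGARITHM BOUND AT ALL TEMPERATURES FOR SURFACES ON A RANDOM SUBSTRATE

Claude

*Autonomous unpublished manuscript*

We consider the two-dimensional discrete Gaussian surface whose height at each site lies in a copy of the integers shifted by an independent uniform random variable. The super-roughness conjecture predicts that at low temperature the mean square height in a box of side $L$ is of order $\log^2 L$. We prove the upper bound in this conjecture: at every temperature, the mean square height at the center is at most $(1+o(1))\log^2L/(16\pi^2)$. This follows from a comparison inequality, valid on all planar graphs, stating that the thermally averaged surface fluctuates no more than the ground state. The constant is attained at zero temperature.

**1. Introduction.** We consider a model of a crystal surface grown on a *disordered substrate*, and ask how large its height fluctuations can be at positive temperature.

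Give each site $p$ of the box $\Lambda_L=[-L,L]^2\cap\mathbb Z^2$ an independent offset $a_p$, uniform on $[0,1)$. A *surface* is a function $\phi$ which vanishes outside the box and satisfies $\phi_p\in a_p+\mathbb Z$ inside it. Given the offsets, a surface is drawn with probability proportional to

$$\exp\Big(-\frac\beta2\sum_{p\sim q}(\phi_p-\phi_q)^2\Big).$$

This is the infinite-activity case of the *random-phase sine-Gordon model*. We write $\langle\cdot\rangle_\beta$ for the average over surfaces and $\mathbb E$ for the average over the substrate.

Cardy and Ostlund [3] and Toner and DiVincenzo [17] predicted that $\mathbb E\langle\phi_0^2\rangle_\beta$ is of order $\log L$ at high temperature, but of order $\log^2L$ at low temperature. Cooling should thus make the surface rougher, and the low-temperature phase is called *super-rough*. The coefficient of the squared logarithm has been computed perturbatively near the transition [15], and studied numerically at zero temperature [14] and at positive temperature [13].

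Much less has been proved. Garban and Sepúlveda [8] obtained a lower bound of order $\log L$ at high temperature, valid for every substrate. They state the super-roughness prediction in their Appendix B, and it is discussed as an open problem in [4], Section 7.1, and [6], Section 6.4. For related work on dimers with random weights, see [7]. In the other direction, the localization theorem of Dembin, Elboim, Hadas and Peled [6] covers ground states in periodic environments, and in two dimensions bounds their height by a multiple of $L^{1/2}$. We know of no published upper bound in the low-temperature phase which is smaller than a power of $L$. Gaussian domination, which gives the upper bound on a flat substrate, is not available here: as remarked in [8], particular substrates should produce heights of order $L$.

Our main result is that, for every $\beta>0$,

$$\mathbb E\langle\phi_0^2\rangle_\beta\le(1+o(1))\frac{\log^2L}{16\pi^2}.$$

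We also prove the corresponding bound for height differences, uniformly in the size of the box. This settles the upper half of the conjecture. We do not prove the matching lower bound at a fixed positive temperature.

The bound is deduced from an exact comparison. On any planar graph, the covariance matrix of the averaged surface $\langle\phi\rangle_\beta$ is dominated by that of the ground state.

The proof uses the interaction energy of two *vortices* placed on the dual graph. Inserting a vortex amounts to a deterministic shift of the substrate, which preserves its law. From this we obtain an identity expressing the variance as a deterministic quantity minus a quadratic functional of the interaction. We then show that, for every substrate, the interaction is a positive semidefinite kernel, so that the subtracted term is nonnegative.

Invariance under shifts is the "statistical tilt symmetry" of [16], and is also central to [6]. The positivity comes from the theory of Lorentzian polynomials of Brändén and Huh [1]; the way we apply that theory to integer flows follows Brändén, Leake and Pak [2] (see also [12]). At zero temperature the interaction has a tree structure, an instance of the link between discrete convexity and tree metrics found by Hirai and Murota [9]. The mean ground state energy, which is a trace of the covariance considered here, is given by a formula of de Jong and Shokrieh [5].

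**2. Notation and main results.** Let $H=(V,E)$ be a finite connected graph embedded in the sphere, possibly with multiple edges, and let $o\in V$ be a root. Put $V'=V\setminus\{o\}$. Functions on $V'$ are given the value $0$ at $o$.

Fix an orientation of each edge, and let $dU\in\mathbb R^E$ be the vector of increments of a function $U$. Write

$$\mathcal E(U,W)=dU\cdot dW,\qquad \mathcal E(U)=\mathcal E(U,U).$$

For $f\in\mathbb R^{V'}$ write $\phi(f)=\sum_pf_p\phi_p$. The Green operator $G$ is defined by requiring $\mathcal E(Gf,\phi)=\phi(f)$ for all $\phi$.

Let $\{a_p,\,p\in V'\}$ be i.i.d. uniform on $[0,1)$. For $0<\beta<\infty$, let $\langle\cdot\rangle_\beta$ be expectation under the measure on $a+\mathbb Z^{V'}$ with weights proportional to $e^{-\beta\mathcal E(\phi)/2}$. For $\beta=\infty$ we use the point mass at the minimizer of $\mathcal E$. This *ground state* is a.s. unique, since ties occur only when $a$ lies on one of countably many hyperplanes.

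The *averaged surface* is $m^\beta=\langle\phi\rangle_\beta$. By the symmetry $a\mapsto-a$, we have $\mathbb E\,m^\beta=0$. Thermal fluctuations about it are described by the following well-known identity [16].

PROPOSITION 2.1. *For all $\beta\in(0,\infty]$ and all $f$,*

$$(2.1)\qquad \mathbb E\langle\phi(f)^2\rangle_\beta=\beta^{-1}f\cdot Gf+\mathbb E\,m^\beta(f)^2 .$$

Any super-roughness must therefore come from the last term, which our first theorem controls. Let $R^*$ be the largest effective resistance between two vertices of the planar dual of $H$.

THEOREM 2.2. *For all $\beta\in(0,\infty)$ and all $f$,*

$$(2.2)\qquad \mathbb E\,m^\beta(f)^2\le\mathbb E\,m^\infty(f)^2\le\big(R^*+\tfrac14\big)\,f\cdot Gf .$$

The model of Section 1 is obtained by taking $V'=\Lambda_L$ and identifying all other sites of $\mathbb Z^2$ with $o$. Here and below, $C$ and the constants in $O(\cdot)$ are absolute.

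THEOREM 2.3. *Consider the model on $\Lambda_L$, with $L\ge2$ and $\beta\in(0,\infty]$.*

(i) *We have*

$$\mathbb E\langle\phi_0^2\rangle_\beta\le\frac{\log^2L}{16\pi^2}+C\log^{3/2}L+\frac C\beta\log L .$$

(ii) *If $p,q\in\Lambda_{L/4}$ and $r=|p-q|\ge2$, then*

$$\mathbb E\langle(\phi_p-\phi_q)^2\rangle_\beta\le\frac{\log^2r}{8\pi^2}+C\log^{3/2}r+\frac C\beta\log r .$$

(iii) *For $\beta=\infty$, the reverse inequalities hold with $-C$ in place of $C$.*

By part (iii), the leading constants cannot be lowered in a bound which is uniform over all large $\beta$. In the physics literature one writes $4\pi^2\,\mathbb E\langle(\phi_p-\phi_q)^2\rangle_\beta\sim A\log^2r$. In these terms, part (ii) says that the amplitude $A$ is at most $1/2$ at every temperature.

Section 3 contains the proof of Proposition 2.1 and the positivity of the vortex interaction. Theorem 2.2 is proved in Section 4, and Theorem 2.3 in Section 5.

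## 3. Interaction of two vortices.

3.1. *Shifts of the substrate.* Throughout this section $\beta<\infty$. Let $\mathcal C=d(\mathbb R^{V'})$ and $\mathcal L=d(\mathbb Z^{V'})$, so that $\mathcal L$ is a lattice of full rank in $\mathcal C\subseteq\mathbb R^E$. Let $P$ be the orthogonal projection onto $\mathcal C$. Define the free energy

$$F(\alpha)=-\frac1\beta\log\sum_{n\in\mathcal L}e^{-\beta|P\alpha+n|^2/2},\qquad\alpha\in\mathbb R^E .$$

This is a smooth function which depends only on the class of $P\alpha$ in the torus $\mathcal C/\mathcal L$. We write $F_e$ for its partial derivative in the coordinate $e$.

Put $\xi=da$. Its class in $\mathcal C/\mathcal L$ is uniformly distributed. Hence, for each deterministic $w\in\mathbb R^E$,

$$(3.1)\qquad F(\xi+w+\cdot)\ \text{ has the same law as }\ F(\xi+\cdot).$$

For $b=dU$, differentiation gives

$$(3.2)\qquad b\cdot\nabla F(\xi)=\mathcal E(U,m^\beta)$$

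and

$$b\cdot\nabla^2F(\xi)\,b=\mathcal E(U)-\beta\big[\langle\mathcal E(U,\phi)^2\rangle_\beta-\mathcal E(U,m^\beta)^2\big].$$

By (3.1), $\mathbb EF(\xi+w)$ does not depend on $w$, so the last expression has mean $0$. Taking $U=Gf$ proves Proposition 2.1; the case $\beta=\infty$ is trivial.

3.2. *Vortices on the dual graph.* Let $\Gamma$ be the dual of $H$, with each edge regarded as an interval of length $1$. The edge dual to $e$ is also labeled $e$, and is oriented so as to cross $e$ from right to left. Derivatives on $\Gamma$ are taken along this orientation. We identify $\mathbb R^E$ with the functions in $L^2(\Gamma)$ which are constant on each edge.

Planarity enters through the standard fact that $\mathcal C$ is the space of divergence-free flows on $\Gamma$, and $\mathcal L$ is the set of such flows with integer values. In particular, for any absolutely continuous function $u$ on $\Gamma$,

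$$(3.3)\qquad \int_\Gamma b\,u'=0\qquad\text{for all }b\in\mathcal C .$$

Fix a vertex $z$ of $\Gamma$. Let $\mathcal H$ be the Hilbert space of absolutely continuous functions with $u(z)=0$ and $\|u\|^2=\int_\Gamma(u')^2<\infty$. A function orthogonal to all the derivatives $u'$ is constant on edges and divergence-free. Thus

$$L^2(\Gamma)=\mathcal C\oplus\{u':u\in\mathcal H\}.$$

Let $g$ be the reproducing kernel of $\mathcal H$. On pairs of vertices it is the Green function of the dual graph killed at $z$. Elsewhere it is the bilinear interpolation of these values, plus $\min(s,t)-st$ when the two points lie at positions $s,t$ on the same edge. So $g$ is Lipschitz, and

$$(3.4)\qquad g(x,x)\le R^*+\tfrac14 .$$

For $x\in\Gamma$, choose a path from $z$ to $x$. Let $\gamma_x\in L^2(\Gamma)$ be the unit flow along it, and let $w_x\in\mathbb R^E$ be the vector of averages of $\gamma_x$ over the edges. Since $\int\gamma_xu'=u(x)$ for $u\in\mathcal H$, we have the orthogonal decomposition

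$$(3.5)\qquad \gamma_x=Pw_x+g(x,\cdot)' .$$

A different path changes $\gamma_x$ and $w_x$ by an element of $\mathcal L$. It follows that $x\mapsto F(\alpha+w_x)$ is a well-defined continuous function on $\Gamma$. For $x$ inside the edge $e$, its derivative is $F_e(\alpha+w_x)$.

The partition function with vortices at $x$ and $y$ is

$$Z(x,y)=\sum_{n\in\mathcal L}\exp\Big(-\frac\beta2\int_\Gamma(\xi+n+\gamma_x+\gamma_y)^2\Big).$$

Define the *interaction* $K$ by

$$e^{-\beta K(x,y)}=\frac{Z(x,y)\,Z(z,z)}{Z(x,z)\,Z(y,z)} .$$

From (3.5),

$$-\beta^{-1}\log Z(x,y)=F(\xi+w_x+w_y)+\tfrac12g(x,x)+\tfrac12g(y,y)+g(x,y).$$

Therefore $K=g+D$, where

$$(3.6)\qquad D(x,y)=F(\xi+w_x+w_y)-F(\xi+w_x)-F(\xi+w_y)+F(\xi).$$

3.3. *Positivity.* We use the following consequence of results of Brändén and Huh.

LEMMA 3.1. *Let $h=\sum_\mu c_\mu t^\mu$ be a polynomial in finitely many variables $\{t_x,\,x\in X\}$. Suppose that $h$ is a product of factors of the form*

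$$\sum_{j=0}^k\kappa_j\,t_x^{\,j}t_y^{\,k-j},\qquad x\ne y,$$

*each with a positive log-concave sequence $(\kappa_j)$. Then for any $\mu\in\mathbb Z_+^X$ with $\sum_x\mu_x=\deg h-2$, the matrix $(c_{\mu+\delta_x+\delta_y})_{x,y\in X}$ has at most one positive eigenvalue.*

PROOF. The *normalization* of $h$ is $\sum_\mu c_\mu t^\mu/\mu!$. A bivariate form whose coefficients are positive and ultra-log-concave is Lorentzian ([1], Example 2.26), so each factor has Lorentzian normalization. A product of polynomials with Lorentzian normalizations again has Lorentzian normalization ([1], Corollary 3.8).

Applying $\partial^\mu$ to the normalization of $h$ gives a quadratic form whose Hessian is the stated matrix. By the definition of a Lorentzian polynomial ([1], Definition 2.1), this Hessian has at most one positive eigenvalue. □

The next two lemmas hold for every substrate.

LEMMA 3.2. *The kernel $M=1-e^{-\beta K}$ is positive semidefinite on $\Gamma$.*

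PROOF. Let $X$ be a finite subset of $\Gamma$ containing all vertices and all midpoints of edges. It cuts $\Gamma$ into oriented segments $\sigma$, each with a length $\ell_\sigma$ and distinct endpoints $\sigma_-,\sigma_+$. Let $\xi_\sigma$ be the value of $\xi$ on $\sigma$.

For $x,y\in X$, the functions $n+\gamma_x+\gamma_y$ with $n\in\mathcal L$ are precisely the integer flows $(j_\sigma)$ satisfying

$$\sum_\sigma j_\sigma(\delta_{\sigma_+}-\delta_{\sigma_-})=\delta_x+\delta_y-2\delta_z .$$

For $N\ge2$, apply Lemma 3.1 to

$$h=\prod_\sigma\ \sum_{|j|\le N}e^{-\beta\ell_\sigma(\xi_\sigma+j)^2/2}\;t_{\sigma_+}^{N+j}\,t_{\sigma_-}^{N-j},$$

with $\mu_v=N\deg v-2\cdot\mathbf 1_{\{v=z\}}$, where $\deg v$ is the number of segments meeting $v$. The coefficient $c_{\mu+\delta_x+\delta_y}$ is the part of the sum $Z(x,y)$ in which all $|j_\sigma|\le N$. Letting $N\to\infty$, we find that $(Z(x,y))_{x,y\in X}$ has at most one positive eigenvalue.

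Since $Z(z,z)>0$, the Schur complement

$$Z(x,y)-\frac{Z(x,z)Z(y,z)}{Z(z,z)}$$

is negative semidefinite. Multiplying it by $-Z(z,z)/(Z(x,z)Z(y,z))$ gives $M$. □

LEMMA 3.3. (i) *The kernel $K$ is positive semidefinite.*

(ii) *For all $x,y,v\in\Gamma$,*

$$K(x,y)\ge\min\{K(x,v),K(v,y)\}-\beta^{-1}\log4 .$$

PROOF. We have $M(x,x)<1$, so $|M(x,y)|<1$ by Lemma 3.2 and the Cauchy–Schwarz inequality. Thus

$$\beta K(x,y)=\sum_{k\ge1}\frac{M(x,y)^k}{k}.$$

Every term is positive semidefinite by the Schur product theorem, which gives (i).

For (ii), test $M$ against $\delta_x+\delta_y-2\delta_v$. This vector has sum $0$, so the quadratic form of $e^{-\beta K}$ is nonpositive on it. Discarding the positive diagonal terms leaves

$$e^{-\beta K(x,y)}\le2e^{-\beta K(x,v)}+2e^{-\beta K(v,y)},$$

and (ii) follows. □

**4. Comparison with the ground state.** In this section we fix a function $U$ on $V'$ and put $b=dU$. Define

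$$\omega_U(u,v)=\int_\Gamma b\,u\,v' .$$

By (3.3), this form is antisymmetric, and is unchanged when constants are added to $u$ or $v$. For a Lipschitz kernel $k$ on $\Gamma\times\Gamma$, define

$$Q_U(k)=-\int_\Gamma\int_\Gamma b(x)\,b(y)\,\partial_xk(x,y)\,\partial_yk(x,y)\,dx\,dy .$$

If $k(x,y)=\sum_iv_i(x)v_i(y)$ is a finite sum, then

$$(4.1)\qquad Q_U(k)=-\sum_{i,j}\omega_U(v_i,v_j)\,\omega_U(v_j,v_i)=\sum_{i,j}\omega_U(v_i,v_j)^2 .$$

We first extend this observation to $K$ and $g$.

LEMMA 4.1. (i) *For $\beta<\infty$ and every substrate, $Q_U(K)\ge0$.*

(ii) *For any orthonormal basis $\{u_i\}$ of $\mathcal H$,*

$$(4.2)\qquad Q_U(g)=\sum_{i,j}\omega_U(u_i,u_j)^2\le\big(R^*+\tfrac14\big)\,\mathcal E(U).$$

PROOF. Divide each edge into $N$ equal parts. Let $\{x_i\}$ be the division points, including the vertices, and let $\{h_i\}$ be the corresponding piecewise linear hat functions. By Lemma 3.3(i), the kernel

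$$K_N(x,y)=\sum_{i,j}K(x_i,x_j)\,h_i(x)h_j(y)$$

has the form required for (4.1). Hence $Q_U(K_N)\ge0$.

The first derivatives of $K_N$ are convex combinations of difference quotients of $K$, so they are bounded uniformly in $N$. They converge to those of $K$ whenever $x\ne y$ and neither point is a vertex, since $K$ is smooth near such pairs. Dominated convergence gives (i).

For (ii), note that $\sum_iu_i(x)^2=g(x,x)$. Hence the series $\partial_yg(x,y)=\sum_iu_i(x)u_i'(y)$ converges in $L^2(\Gamma\times\Gamma)$, as does the corresponding series for $\partial_xg$. Passing to the limit in (4.1) gives the equality in (4.2).

By Bessel's inequality, $\sum_j\omega_U(u_i,u_j)^2\le\int b^2u_i^2$. Sum over $i$ and use (3.4) to obtain the inequality. □

The next identity links the heights to the vortex interaction.

LEMMA 4.2. *For $\beta<\infty$,*

$$(4.3)\qquad \mathbb E\,\mathcal E(U,m^\beta)^2=Q_U(g)-\mathbb E\,Q_U(K).$$

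PROOF. Let $x$ and $y$ lie inside the edges $e$ and $e'$. From (3.6),

$$\begin{aligned}\partial_xD&=F_e(\xi+w_x+w_y)-F_e(\xi+w_x),\\ \partial_yD&=F_{e'}(\xi+w_x+w_y)-F_{e'}(\xi+w_y).\end{aligned}$$

Both are bounded, and both have mean $0$ by (3.1). Since $K=g+D$ with $g$ deterministic,

$$(4.4)\qquad \mathbb E\,Q_U(K)=Q_U(g)+\mathbb E\,Q_U(D).$$

Expand $\partial_xD\,\partial_yD$ into four terms, and apply (3.1) to each term separately. Using the shifts $w_x+w_y$, $w_y$, $w_x$ and $0$, respectively, we get

$$\begin{aligned}\mathbb E[\partial_xD\,\partial_yD]={}&\mathbb E[F_e(\xi)F_{e'}(\xi)]-\mathbb E[F_e(\xi+w_x)F_{e'}(\xi)]\\&-\mathbb E[F_e(\xi)F_{e'}(\xi+w_y)]+\mathbb E[F_e(\xi+w_x)F_{e'}(\xi+w_y)]\\={}&\mathbb E[J(x)J(y)],\end{aligned}$$

where $J(x)=F_e(\xi+w_x)-F_e(\xi)$ for $x$ in the edge $e$. Consequently

$$\mathbb E\,Q_U(D)=-\mathbb E\Big(\int_\Gamma bJ\Big)^2 .$$

The first term of $J$ is the derivative of the continuous function $x\mapsto F(\xi+w_x)$. By (3.3), it contributes nothing to $\int bJ$. So, using (3.2),

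$$\int_\Gamma bJ=-b\cdot\nabla F(\xi)=-\mathcal E(U,m^\beta).$$

Substituting in (4.4) gives (4.3). □

It remains to show that the last term of (4.3) disappears at zero temperature. We now show the dependence of $F$ and $K$ on $\beta$ by a superscript.

LEMMA 4.3. *We have $\mathbb E\,\mathcal E(U,m^\infty)^2=Q_U(g)$.*

PROOF. As $\beta\to\infty$, the functions $F^\beta$ converge uniformly to

$$F^\infty(\alpha)=\tfrac12\operatorname{dist}(P\alpha,\mathcal L)^2 .$$

Define $K^\infty=g+D$ by using $F^\infty$ in (3.6). Then $K^\beta\to K^\infty$ uniformly.

The Hessian of $F^\beta$ is at most the identity, so

$$F^\beta\big(\alpha-\nabla F^\beta(\alpha)\big)\le F^\beta(\alpha)-\tfrac12|\nabla F^\beta(\alpha)|^2 .$$

The functions $F^\beta$ are uniformly bounded for $\beta\ge1$, and hence so are their gradients.

Suppose $P\alpha$ has a unique nearest point in $\mathcal L$. Then $F^\infty$ is smooth near $\alpha$. Also $\nabla F^\beta(\alpha)\to\nabla F^\infty(\alpha)$, because $\nabla F^\beta(\alpha)$ is the Gibbs average of $P\alpha+n$. For fixed $x$ and $y$, all four arguments in (3.6) a.s. have this uniqueness property.

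By Fubini's theorem and dominated convergence, (4.3) therefore extends to $\beta=\infty$. Moreover, with probability $1$, $K^\infty$ is smooth near almost every pair $(x,y)$.

We claim that $\partial_xK^\infty\,\partial_yK^\infty=0$ at each such pair. If both derivatives were nonzero, we could move $x$ and $y$ slightly in the directions of increase, to points $x'$ and $y'$ satisfying

$$\min\{K^\infty(x,y'),\,K^\infty(x',y'),\,K^\infty(x',y)\}>K^\infty(x,y).$$

But Lemma 3.3(ii) gives $K^\infty(x,y)\ge\min\{K^\infty(x,v),K^\infty(v,y)\}$ for all triples. Applying this twice, along the chain $x,y',x',y$, yields a contradiction. So $Q_U(K^\infty)=0$ a.s. □

PROOF OF THEOREM 2.2. Take $U=Gf$, so that $\mathcal E(U,m^\beta)=m^\beta(f)$ and $\mathcal E(U)=f\cdot Gf$. Lemmas 4.1(i) and 4.2 give $\mathbb E\,m^\beta(f)^2\le Q_U(g)$. By Lemma 4.3 the right-hand side equals $\mathbb E\,m^\infty(f)^2$, and (4.2) supplies the remaining inequality. □

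## 5. Asymptotics for the square lattice.

5.1. *Functions supported away from the boundary.* We now take $V'=\Lambda_L$, and write $G_L$ for the Green operator. The dual $\Gamma$ is the square grid with vertices $\{-L-\frac12,\dots,L+\frac12\}^2$, and we choose $z=(\frac12,\frac12)$.

Put $\|U\|_L=Q_U(g)^{1/2}$. This is a seminorm, by (4.2). The grid satisfies $R^*\le C\log L$ (see [11], Chapter 2), so

$$(5.1)\qquad \|U\|_L^2\le C\,\mathcal E(U)\log L .$$

Since $G_L(0,0)\le C\log L$, this already gives the order $\log^2L$ in Theorem 2.3(i). The rest of the argument identifies the constant and treats height differences. By (5.1), we may assume that $L$ is large.

We use a standard estimate. Suppose $u$ is discrete harmonic in a box of side comparable to $L$. Then on a concentric box which is smaller by a fixed factor,

$$(5.2)\qquad |du|\le CL^{-1}\mathcal E(u)^{1/2}.$$

This is the mean value inequality applied to the increments of $u$, which are also harmonic; see [10], Chapter 6.

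For $k\in[-\pi,\pi]^2$, let

$$\lambda(k)=4\sin^2\frac{k_1}2+4\sin^2\frac{k_2}2,\qquad \ell(k)=\frac1{4\pi}\log\frac{2\pi}{|k|}.$$

Define a second seminorm by

$$[U]^2=\frac1{(2\pi)^2}\int\ell(k)\,\lambda(k)\,|\hat U(k)|^2\,dk .$$

Without the factor $\ell$, the right-hand side would be $\mathcal E(U)$.

LEMMA 5.1. *If $U$ is supported in $\Lambda_{L/2}$, then $\|U\|_L^2=[U]^2+O(\mathcal E(U))$.*

PROOF. We regard functions as defined modulo constants. By (4.2), $\|U\|_L^2$ is the squared Hilbert–Schmidt norm of $\omega_U$ on $\mathcal H$.

We first compare $\mathcal H$ with the space $\mathcal H_\infty$ of finite-energy functions on the infinite dual lattice which are linear on each edge. Both contain the space $\mathcal H_0$ of edgewise linear functions which vanish at all vertices except the interior vertices of $\Gamma$.

Let $\{v_i\}$ be an orthonormal basis of the orthogonal complement of $\mathcal H_0$, in either $\mathcal H$ or $\mathcal H_\infty$. By antisymmetry and Bessel's inequality, the squared Hilbert–Schmidt norm on the larger space exceeds that on $\mathcal H_0$ by at most

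$$(5.3)\qquad 2\int b(x)^2\sum_i\big(v_i(x)-v_i(z)\big)^2\,dx .$$

The sum in (5.3) is the supremum of $(v(x)-v(z))^2$ over unit vectors $v$ in the complement. Such a function is discrete harmonic at the interior vertices of $\Gamma$, has discrete energy at most $1$, and varies by at most $1$ along an edge. So (5.2) gives $|v(x)-v(z)|\le C$ on the support of $b$, and (5.3) is $O(\mathcal E(U))$. It therefore suffices to compute the norm on $\mathcal H_\infty$.

For edgewise linear $u$, let $\nabla_iu(p)$ be the mean of its increments along the two sides in direction $i$ of the unit square centered at $p$. The flow $b$ is the sum over $p$ of $U_p$ times a unit circulation around this square. Integrating $u\,v'$ around each square gives

$$\omega_U(u,v)=\pm\sum_pU_p\,(\nabla_1u\,\nabla_2v-\nabla_2u\,\nabla_1v)(p).$$

The operator $(\nabla_1,\nabla_2)$ has Fourier symbol $is(k)$, where

$$s(k)=\Big(2\sin\frac{k_1}2\cos\frac{k_2}2,\ 2\sin\frac{k_2}2\cos\frac{k_1}2\Big).$$

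By recurrence, finitely supported functions are dense in $\mathcal H_\infty$. The Fourier transform therefore identifies its complexification with $L^2(\lambda\,dk/(2\pi)^2)$. The squared Hilbert–Schmidt norm becomes $(2\pi)^{-2}\int S(k)|\hat U(k)|^2dk$, with

$$S(k)=\frac1{(2\pi)^2}\int_{[-\pi,\pi]^2}\frac{\big(s(l)\times s(l-k)\big)^2}{\lambda(l)\,\lambda(l-k)}\,dl .$$

Here $\times$ denotes the determinant of two planar vectors.

Since $|s|^2\le\lambda$, the integrand is at most $1$, and the region $|l|\le2|k|$ contributes $O(|k|^2)$. For $|l|>2|k|$, we have

$$s(l)\times s(l-k)=-l\times k+O(|k||l|^3),\qquad\frac1{\lambda(l)\lambda(l-k)}=\frac{1+O(|k|/|l|+|l|^2)}{|l|^4}.$$

The integrand there is $(l\times k)^2/|l|^4+O(|k|^3/|l|^3+|k|^2)$. Integrating in polar coordinates,

$$S(k)=\frac{|k|^2}{4\pi}\log\frac{2\pi}{|k|}+O(|k|^2)=\lambda(k)\big(\ell(k)+O(1)\big),$$

which proves the lemma. □

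5.2. *Proof of Theorem* 2.3. For a finitely supported function $\nu$ with $\sum_p\nu_p=0$, put

$$I(\nu)=\frac1{(2\pi)^2}\int\frac{\ell(k)\,|\hat\nu(k)|^2}{\lambda(k)}\,dk .$$

LEMMA 5.2. *Let $2\le r\le L$. Let $\nu$ be supported on a subset of $\Lambda_{L/4}$ of diameter at most $r$, with $\sum\nu_p=0$ and $\sum|\nu_p|\le2$. Then $\nu\cdot G_L\nu\le C\log r$, and*

$$\big|\,\|G_L\nu\|_L-I(\nu)^{1/2}\big|\le C\sqrt{\log r}.$$

PROOF. Put $U=G_L\nu$ and $U_1=G_{\lfloor L/2\rfloor}\nu$. Let $U_\infty$ be a finite-energy solution of $-\Delta U_\infty=\nu$ on $\mathbb Z^2$, so that $[U_\infty]^2=I(\nu)$. The Dirichlet principle and the bound $|\hat\nu(k)|\le C\min(1,r|k|)$ give

$$\mathcal E(U_1)\le\mathcal E(U)\le\mathcal E(U_\infty)\le C\log r .$$

This proves the first assertion. By Lemma 5.1, it also gives

$$(5.4)\qquad \big|\,\|U_1\|_L-[U_1]\big|\le C\sqrt{\log r}.$$

Let $W$ be either $U-U_1$ or $U_\infty-U_1$. It is harmonic in $\Lambda_{L/2}$, so $\mathcal E(W,U_1)=0$. Using (5.2),

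$$\mathcal E(W)=\sum_p\nu_pW_p\le C\,\frac rL\,\mathcal E(W)^{1/2}.$$

Hence $\mathcal E(W)\log L\le C(r/L)^2\log L\le C\log r$. In particular, by (5.1),

$$(5.5)\qquad \|U-U_1\|_L^2\le C\log r .$$

Now take $W=U_\infty-U_1$. Then $-\Delta W$ is obtained by sweeping $\nu$ onto the outer boundary of $\Lambda_{L/2}$ by simple random walk. It has sum $0$ and total variation at most $2$, so $|\lambda\hat W|\le CL|k|$.

The frequencies $|k|\le L^{-2}$ thus contribute at most $CL^{-2}\log L$ to $[W]^2$. The others contribute at most $C\,\mathcal E(W)\log L$. Therefore

$$(5.6)\qquad [U_\infty-U_1]^2\le C\log r .$$

Combining (5.4)–(5.6) by the triangle inequality completes the proof. □

For $\nu$ as in Lemma 5.2, the bound $|\hat\nu(k)|\le C\min(1,r|k|)$ also gives

$$(5.7)\qquad I(\nu)=\frac1{16\pi^3}\int_{1/r\le|k|\le1}|\hat\nu(k)|^2\,\frac{\log(1/|k|)}{|k|^2}\,dk+O(\log r).$$

First take $\nu=\delta_p-\delta_q$ and $r=|p-q|$. The average of $|\hat\nu|^2$ over the circle $|k|=t$ is $2-2J_0(rt)=2+O((rt)^{-1/2})$, where $J_0$ is the Bessel function. So $I(\nu)=\log^2r/(8\pi^2)+O(\log r)$, and Lemma 5.2 yields

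$$(5.8)\qquad \|G_L(\delta_p-\delta_q)\|_L^2=\frac{\log^2r}{8\pi^2}+O(\log^{3/2}r).$$

Next take $\nu=\delta_0-\rho$ and $r=L$, where $\rho$ is the uniform distribution on $\Lambda_{L/4}$. Since $|\hat\rho(k)|\le C/(L|k|)$, (5.7) gives $I(\nu)=\log^2L/(16\pi^2)+O(\log L)$. Also

$$\mathcal E(G_L\rho)=\rho\cdot G_L\rho\le CL^2\sum_p\rho_p^2\le C,$$

so $\|G_L\rho\|_L\le C\sqrt{\log L}$ by (5.1). Together with Lemma 5.2, this gives

$$(5.9)\qquad \|G_L\delta_0\|_L^2=\frac{\log^2L}{16\pi^2}+O(\log^{3/2}L).$$

Finally, Proposition 2.1, Theorem 2.2 and Lemma 4.3 show that

$$\mathbb E\langle\phi(f)^2\rangle_\beta\le\|G_Lf\|_L^2+\beta^{-1}f\cdot G_Lf,$$

with equality when $\beta=\infty$. The quantity $f\cdot G_Lf$ is $O(\log L)$ for $f=\delta_0$, and is $O(\log r)$ for $f=\delta_p-\delta_q$. All three parts of the theorem now follow from (5.8) and (5.9). □

REMARK 5.1. The identity (4.3) is exact, so it also identifies what remains of the conjecture. With $U=G_L\delta_0$, the surface is super-rough at inverse temperature $\beta$ if and only if

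$$\limsup_{L\to\infty}\frac{\mathbb E\,Q_U(K^\beta)}{Q_U(g)}<1 .$$

We have shown that this ratio lies in $[0,1]$, and that it tends to $0$ as $\beta\to\infty$ for each fixed $L$. Our argument does not make that convergence uniform in $L$.
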